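\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{rema}{Remark}[section]
\newtheorem{propo}[rema]{Proposition}
\newtheorem{theo}[rema]{Theorem}
\newtheorem{defi}[rema]{Definition}
\newtheorem{lemma}[rema]{Lemma}
\newtheorem{corol}[rema]{Corollary}
\newtheorem{nota}[rema]{Notation}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ci}{\mathbb{C}_\infty}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\im}[1]{|#1|_{\mathrm{i}}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\pf}{\noindent{\it Proof}\hspace{2ex}}
\newcommand{\epf}{\hspace{1em}$\square$\vspace{1em}}

\title{{\bf Logarithmic expansions at cusps and unbounded denominators
for Drinfeld modular forms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

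\begin{document}
\maketitle

\begin{abstract}
We prove that a Drinfeld modular form on a subgroup of finite index in
$\SL_2(\F_q[t])$ whose $u$-expansion has bounded denominators is a
modular form on a congruence subgroup. This answers a question of
Calegari, Dimitrov and Tang, for every $q$ and every weight.
\end{abstract}

\vspace{2em}

In this paper we prove the function field analogue of the unbounded
denominators conjecture. The classical conjecture was proved by
Calegari, Dimitrov and Tang \cite{CDT}: a modular form on a subgroup
of finite index in $\SL_2(\Z)$ with integral Fourier coefficients is
modular on a congruence subgroup. In Section 7.4 of \cite{CDT} they ask
whether the same is true for subgroups of finite index in
$\SL_2(\F_q[t])$ and forms whose $u$-expansions have, up to a scalar,
coefficients in $\F_q[t]$. We show that it is
(Theorem \ref{main}). In fact, invariance under a single matrix that is
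not upper triangular is enough.

The new difficulty in characteristic $p$ is that the monodromy at a cusp
is unipotent, and in general no change of level removes it. We treat it
by expanding in logarithms on which the monodromy acts by translation.
Huang, Lepowsky and Zhang \cite{HLZ} use similar expansions for the
nonsemisimple monodromy of intertwining operators. In Section 1 we state the theorem,
develop these expansions, and bound the degree of the field generated by
the integral series having a given symmetry. In Section 2 we show that
the dilates of a counterexample would violate this bound. We then deduce
that noncongruence denominators grow exponentially at some prime, and we
treat vector-valued forms.

\section{Drinfeld modular forms, logarithmic expansions and integral
series with a symmetry}

This section has two aims. The first is to show that exponentially many
dilates $h(az)$ of a modular function share a symmetry of small degree.
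The second is to show that such a symmetry leaves room for few integral
series. We begin with the standard analytic facts, for which we refer to
\cite{Go} and \cite{Ge}.

\begin{nota}{\rm
Let $q$ be a power of a prime $p$. Put $A=\F_q[t]$, $K=\F_q(t)$ and
$K_\infty=\F_q((1/t))$, with $|t|=q$, and let $\Ci$ be the completion of
an algebraic closure of $K_\infty$. The Drinfeld half-plane is
$\Omega=\Ci\setminus K_\infty$, and ``holomorphic'' means rigid
analytic. Since $\Omega$ is connected, its holomorphic functions form a
domain and satisfy the identity theorem. Put
$\im{z}=\min_{x\in K_\infty}|z-x|$.

We write $\Gamma=\SL_2(A)$. For $0\ne N\in A$, $\Gamma(N)$ is the kernel
of reduction modulo $N$, and $\Gamma_0(N)$ consists of the matrices in
$\Gamma$ that are upper triangular modulo $N$. A {\em congruence
subgroup} is one containing some $\Gamma(N)$. For $k\in\Z$, the group
$\GL_2(K)$ acts on functions on the right by
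\[
(f|_k\gamma)(z)=(cz+d)^{-k}f(\gamma z),\qquad \gamma=\mat abcd .
\]
For $0\neq a\in A$ we put $T_a=\mat a001$, and we call $f_a(z)=f(az)$ a
{\em dilate} of $f$.}
\end{nota}

For $\gamma\in\Gamma$ one has
\begin{equation}\label{imag}
\im{\gamma z}=\im{z}\,|cz+d|^{-2}.
\end{equation}
If $\Lambda\subset\Ci$ is a subgroup meeting every ball in a finite set,
then
\[
e_\Lambda(z)=z\prod_{0\ne\lambda\in\Lambda}\Big(1-\frac z\lambda\Big)
=\Big(\sum_{\lambda\in\Lambda}\frac1{z+\lambda}\Big)^{-1}
\]
is entire and additive, and it identifies the rigid space $\Ci/\Lambda$
with $\Ci$. Let $\tilde\pi$ be the Carlitz period and put
\[
u(z)=\frac1{\tilde\pi e_A(z)},\qquad
\omega=|\tilde\pi|=q^{q/(q-1)}>q .
\]
The functional equation of the Carlitz exponential gives
\begin{equation}\label{carlitz}
u(tz)^{-1}=u(z)^{-q}+t\,u(z)^{-1},\qquad
u(az)\in u^{|a|}A[[u]]^\times\quad(0\ne a\in A).
\end{equation}
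The numbers $u((z+b)/t)^{-1}$, $b\in\F_q$, are therefore the roots of
$X^q+tX-u(z)^{-1}$. Multiplying them and iterating, we get
\begin{equation}\label{distr}
\prod_{b\in A/t^nA}u\Big(\frac{z+b}{t^n}\Big)=u(z)\qquad(n\ge0).
\end{equation}

If $\im z<1$, then after a translation by $A$ we have $|z|<1$, and
$|e_A(z)|=|z|<1$. If $\im z\ge1$, then after such a translation we have
$|z|=\im z$, and
$|e_A(z)|=|z|\prod_{0\ne a\in A}\max(1,|z/a|)$. Thus $u$ identifies
$\{\im z\ge1\}/A$ with the punctured disc $0<|u|\le\omega^{-1}$. The set
$\im z=1$ corresponds to the circle $|u|=\omega^{-1}$, and
$\im z\to\infty$ corresponds to $u\to0$. By (\ref{carlitz}),
\begin{equation}\label{absu}
|u(z)|=\omega^{-q^m}\quad\mbox{if }\ \im z=q^m,\ m=0,1,2,\dots.
\end{equation}

An $A$-periodic holomorphic function $\varphi$ on $\Omega$ thus has a
{\em $u$-expansion} $\sum x_\nu u^\nu$, convergent for $\im z\ge1$. We
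call $\varphi$ {\em regular at $\infty$} if no negative powers occur, or
equivalently, if $\varphi$ is bounded for large $\im z$. In that case
the maximum principle on a disc reads
\begin{equation}\label{gauss}
\max_\nu|x_\nu|\,\omega^{-\nu}
=\sup_{\im z=1}|\varphi(z)|=\sup_{\im z\ge1}|\varphi(z)|.
\end{equation}

\begin{defi}{\rm
Let $\cR$ be the ring of $A$-periodic holomorphic functions on $\Omega$
whose $u$-expansions lie in $A((u))=A[[u]][u^{-1}]$. A holomorphic
function $f$ on $\Omega$ has {\em bounded denominators} if $xf_N\in\cR$
for some $x\in K^\times$ and some nonzero $N\in A$. In other words, $xf$
has an expansion in $u(z/N)$ with coefficients in $A$ and finitely many
negative powers.}
\end{defi}

By (\ref{carlitz}), $\cR$ is stable under dilation. Our main result is
the following; its proof is completed in Section 2.

\begin{theo}\label{main}
Let $k\in\Z$, and let $f$ be a holomorphic function on $\Omega$ with
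bounded denominators. Assume one of the following:

(a) $f|_k\gamma=f$ for all $\gamma$ in a subgroup of finite index in
$\SL_2(A)$;

(b) more generally, $f|_k\gamma$ is a scalar multiple of $f$ for one
$\gamma\in\GL_2(K)$ that is not upper triangular.

\noindent Then $f|_k\gamma=f$ for all $\gamma$ in a congruence subgroup
of $\SL_2(A)$.
\end{theo}

\begin{rema}{\rm
Case (a) answers the question in \cite{CDT}. No growth condition is
imposed at the other cusps. The opposite implication, that congruence
forms with coefficients in $K$ have bounded denominators, belongs to the
algebraic theory begun in \cite{Go}, and we do not use it. We know of no
earlier result on the question; the recent quantitative work \cite{Gu}
concerns $\SL_2(\Z)$. Our overall plan, to play an upper bound for
integral series against the supply of dilates of a counterexample, is
that of \cite{CDT}. As for (b), we recall that Dimitrov has announced in
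lectures a converse theorem without twists for classical series with
integral coefficients, so the idea that one symmetry can suffice is not
ours.}
\end{rema}

We shall use a few particular elements of $\cR$. Put $\kappa=q^2-1$, and
let $g$ and $\Delta$ be the normalized modular forms on $\GL_2(A)$ of
weights $q-1$ and $\kappa$ (see \cite{Ge}). They satisfy
\[
g\in1+uA[[u]],\qquad \Delta\in-u^{q-1}+u^qA[[u]],
\]
and $\Delta$ has no zeros on $\Omega$. So the $\GL_2(A)$-invariant
function $j=g^{q+1}/\Delta$ lies in $\cR$. In terms of the Eisenstein
series $E_m(z)=\sum_{(c,d)\ne(0,0)}(cz+d)^{-m}$, both $g^{q+1}$ and
$\Delta$ are linear combinations of $E_{q-1}^{q+1}$ and $E_\kappa$. We
also need the Eisenstein series of weight one
\begin{equation}\label{eps}
\varepsilon(z)=\frac1{\tilde\pi}
\sum_{\substack{a,b\in A\\ a\equiv1\bmod t}}\frac1{az+b}
=\sum_{a\equiv1\bmod t}u(az)=\frac1{\tilde\pi\,e_{tAz+A}(z)}.
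\end{equation}
The first expression shows that $\varepsilon|_1\gamma=\varepsilon$ for
$\gamma\in\Gamma(t)$. The second shows that
$\varepsilon\in u+u^2A[[u]]$, and the third that $\varepsilon$ has no
zeros. Hence $\varepsilon$ is a unit of $\cR$.

\begin{rema}\label{nolevel}{\rm
A subgroup of finite index in $\Z$ is an ideal. For this reason a
classical modular function has a Puiseux expansion at every cusp, and
the argument of \cite{CDT} is organized around a common multiple of the
cusp widths. But $A$ has uncountably many subgroups of finite index, and
only countably many of them contain a nonzero ideal. So at the cusps
other than $\infty$ we cannot assume that our function has an expansion
in any $u(z/N)$. Logarithms supply the missing expansion.}
\end{rema}

\begin{defi}{\rm
Let $\chi:A\to\F_p$ be a nonzero additive map, and choose $\lambda_0$
with $\chi(\lambda_0)=1$. The {\em logarithm attached to $\chi$} is the
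entire additive function
$\log_\chi(z)=e_{\ker\chi}(z)/e_{\ker\chi}(\lambda_0)$. It satisfies
\begin{equation}\label{logshift}
\log_\chi(z+\lambda)=\log_\chi(z)+\chi(\lambda)\qquad(\lambda\in A).
\end{equation}}
\end{defi}

\begin{propo}\label{logexp}
Let $\varphi$ be holomorphic on $\Omega$ and periodic under a subgroup
$\Lambda$ of finite index in $A$. Let $\chi_1,\dots,\chi_s$ be a basis
of ${\rm Hom}(A/\Lambda,\F_p)$. Then
\begin{equation}\label{expansion}
\varphi(z)=\sum_{m\in\{0,\dots,p-1\}^s}\varphi^{[m]}(z)\,
\log_{\chi_1}(z)^{m_1}\cdots\log_{\chi_s}(z)^{m_s},
\end{equation}
where the $\varphi^{[m]}$ are $A$-periodic holomorphic functions on
$\Omega$.
\end{propo}
\pf The map $\chi=(\chi_1,\dots,\chi_s)$ identifies $A/\Lambda$ with
$\F_p^s$. The Vandermonde matrix $(x^m)_{x\in\F_p,\,0\le m<p}$ is
invertible, and so is its $s$-th tensor power. Hence there is a unique
polynomial $Q(z;X)$ in $X=(X_1,\dots,X_s)$, with holomorphic
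coefficients and of degree less than $p$ in each variable, such that
\[
\varphi(z+\lambda)=Q(z;\chi(\lambda))\qquad(\lambda\in A).
\]
Uniqueness gives $Q(z+\lambda;X)=Q(z;X+\chi(\lambda))$. Write
$\log(z)=(\log_{\chi_1}(z),\dots,\log_{\chi_s}(z))$. By
(\ref{logshift}), the polynomial $Q(z;X-\log(z))$ has $A$-periodic
coefficients. Its value at $X=\log(z)$ is $Q(z;0)=\varphi(z)$. \epf

\begin{rema}{\rm
This is a characteristic $p$ version of the device in the proof of
Proposition 3.29 of \cite{HLZ}. There the monodromy acts by adding
multiples of $2\pi i$ to $\log x$, and the logarithmic components are
recovered from finitely many monodromy translates by inverting a
Vandermonde matrix. For logarithmic expansions of classical
vector-valued modular forms, see \cite{KM}. In both places there is one
logarithm and the issue is its degree. Here the degree in each logarithm
is less than $p$, and the issue is the number of logarithms.}
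\end{rema}

The next result rests on the fact that the monodromy of a dilated
logarithm depends additively on a parameter. As a result, the number of
independent logarithms needed for all the dilates $h_a$, $a\mid M$,
grows with the degree of $M$ and not with its number of divisors.

\begin{propo}\label{common}
Let $h$ be a holomorphic function on $\Omega$ invariant under a subgroup
of finite index in $\Gamma$. There is an integer $s\ge0$ such that for
every monic $M\in A$, all the dilates $h_a$ with $a\mid M$ are invariant
under one matrix $\mat10c1$ with
\[
0\neq c\in A,\qquad \deg c\le(s+1)(\deg M+1).
\]
\end{propo}
\pf A function $\psi$ is invariant under $\mat10\lambda1$ exactly when
$\psi(1/z)$ has period $\lambda$. So $\varphi(z)=h(1/z)$ is periodic
under a subgroup of finite index in $A$, and it has an expansion
(\ref{expansion}). This defines $s$. For $a\mid M$ we have
\[
h_a(1/z)=\varphi(z/a)
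=\sum_m\varphi^{[m]}(z/a)\prod_{i=1}^s\log_{\chi_i}(z/a)^{m_i}.
\]
Let $\mu\in A$. The substitution $z\mapsto z+M\mu$ leaves the
coefficients $\varphi^{[m]}(z/a)$ unchanged and adds $\chi_i((M/a)\mu)$
to $\log_{\chi_i}(z/a)$. We may therefore take $c=M\mu$, provided that
$\mu\ne0$ and
\begin{equation}\label{kill}
\chi_i(b\mu)=0\quad\mbox{for }1\le i\le s
\mbox{ and all }b\in A\mbox{ with }\deg b\le\deg M.
\end{equation}
The expression $\chi_i(b\mu)$ is $\F_p$-linear in $b$, so it is enough
to let $b$ run through a basis over $\F_p$. With $q=p^e$, this leaves
$es(\deg M+1)$ linear conditions on $\mu$. The polynomials of degree at
most $s(\deg M+1)$ form an $\F_p$-space of dimension $es(\deg M+1)+e$,
so some nonzero one satisfies (\ref{kill}). \epf

We now turn to the effect of a symmetry on integral series.

\begin{propo}\label{bound}
There is a constant $C$, depending only on $q$, with the following
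property. Let $\gamma=\mat abcd\in\Gamma$ with $c\ne0$, put
$n=2\deg c+1$, and let $\cR^\gamma=\{h\in\cR\mid h\circ\gamma=h\}$. Then:

(a) The span of $\cR^\gamma$ over $K(j)$ has dimension at most
$Cn^2q^n$.

(b) The subgroup of $\Gamma$ fixing every element of $\cR^\gamma$ has
index at most $Cn^2q^n$.
\end{propo}

Two lemmas prepare the proof. For an $A$-periodic holomorphic function
$\varphi$ and $n\ge0$, put
\[
\|\varphi\|_n=\sup\{|\varphi(z)|\;:\;\im z=q^{-n}\}.
\]
This is finite, since every such $z$ has an $A$-translate in the
affinoid $\{|z|\le1,\ \im z\ge q^{-n}\}$.

\begin{lemma}\label{maxpr}
If $\varphi$ is regular at $\infty$, then $|\varphi(z)|\le\|\varphi\|_n$
whenever $\im z\ge q^{-n}$.
\end{lemma}
\pf Translation by $A$ permutes the $q^n$ functions
$\varphi((z+b)/t^n)$, $b\in A/t^nA$, and they are bounded for large
$\im z$. So their elementary symmetric functions $\sigma_m$ are
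$A$-periodic and regular at $\infty$. We have
$|\sigma_m(z)|\le\|\varphi\|_n^m$ for $\im z=1$, and hence for
$\im z\ge1$ by (\ref{gauss}). By the ultrametric inequality, every root
of $\sum_m(-1)^m\sigma_m(z)X^{q^n-m}$ then has absolute value at most
$\|\varphi\|_n$. One of the roots is $\varphi(z/t^n)$. \epf

\begin{lemma}\label{gain}
Let $\gamma$ and $n$ be as in Proposition \ref{bound}. Let $\Phi$ be an
$A$-periodic holomorphic function whose $u$-expansion begins with
$xu^\nu$, where $x\ne0$ and $\nu\ge0$. If $\Phi|_w\gamma=\Phi$ for some
$w\ge0$, then
\[
|x|\le q^w\,\|\Phi\|_n\;q^{-\nu/(2q^n)}.
\]
\end{lemma}
\pf Put $B=\|\Phi\|_n$. The function $\Phi(z)^{q^n}u(t^nz)^{-\nu}$ is
holomorphic, $A$-periodic and, by (\ref{carlitz}), regular at $\infty$.
By (\ref{absu}) its norm $\|\cdot\|_n$ is $B^{q^n}\omega^\nu$. When
$\im z=q$ we have $|u(t^nz)|=\omega^{-q^{n+1}}$, so Lemma \ref{maxpr}
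gives
\begin{equation}\label{schwarz}
|\Phi(z)|\le B\,\omega^{-\nu(q-q^{-n})}\le B\,\omega^{-3\nu/2}
\qquad(\im z=q).
\end{equation}

Next consider the $A$-periodic function
\[
\Psi(z)=\prod_{\beta\in A/t^nA}\Phi\Big(\frac{z+\beta}{t^n}\Big).
\]
By (\ref{distr}), $\Psi/u^\nu$ tends to $x^{q^n}$ as $\im z\to\infty$.
So the expansion of $\Psi$ begins with $x^{q^n}u^\nu$.

Let $\im z=1$. Each factor of $\Psi(z)$ has absolute value at most $B$,
and the symmetry gives a better bound for one of them. Since
$\im{z+t^nd/c}=1$, there is $\beta\in A$ with $|z+\beta+t^nd/c|=1$. The
point $z'=(z+\beta)/t^n$ satisfies
\[
\im{z'}=q^{-n},\qquad |cz'+d|=|c|\,q^{-n},\qquad
\im{\gamma z'}=q^n|c|^{-2}=q,
\]
the last by (\ref{imag}). Hence by (\ref{schwarz}),
\[
|\Phi(z')|=|cz'+d|^{-w}\,|\Phi(\gamma z')|\le q^{nw}B\,\omega^{-3\nu/2}.
\]
Applying (\ref{gauss}) to $\Psi$, we obtain
\[
|x|^{q^n}\omega^{-\nu}\le q^{nw}B^{q^n}\omega^{-3\nu/2}.
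\]
Now take $q^n$-th roots and use $n\le q^n$ and $\omega>q$. \epf

\noindent{\it Proof of Proposition \ref{bound}}\hspace{2ex}
(a): If $\im z=q^{-n}$, every nonzero element of $Az+A$ has absolute
value at least $q^{-n}$. So $\|E_m\|_n\le q^{mn}$, and there is an
integer $C_0\ge0$, depending only on $q$, such that
\begin{equation}\label{normg}
\|g^{q+1}\|_n\le q^{\kappa n+C_0},\qquad
\|\Delta\|_n\le q^{\kappa n+C_0}.
\end{equation}

Let $h_1,\dots,h_m\in\cR^\gamma$ be linearly independent over $K(j)$.
Let $D$ be a positive integer so large that every $u^Dh_l$ is regular at
$\infty$ and every $\|h_l\|_n$ is at most $q^D$. Let $V$ be the set of
functions
\[
\Phi=\sum_{l=1}^m\sum_{i=0}^{D-1}x_{li}\,\Delta^{2D}j^ih_l,
\qquad x_{li}\in A,\quad\deg x_{li}<D.
\]
It is an $\F_q$-space of dimension $mD^2$. Since
$\Delta^{2D}j^i=g^{(q+1)i}\Delta^{2D-i}$, each $\Phi\in V$ has its
expansion in $A[[u]]$. It satisfies $\Phi|_w\gamma=\Phi$ with
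$w=2\kappa D$, and by (\ref{normg}),
\[
q^w\|\Phi\|_n\le q^{\,2\kappa D+2D+2D(\kappa n+C_0)}\le q^L,
\]
where $L=C_1nD$ and $C_1=4\kappa+2C_0+2$.

Suppose that $\Phi\in V$ is nonzero and begins with $xu^\nu$. Then $x$
is a nonzero element of $A$, and Lemma \ref{gain} gives
\[
0\le\deg x\le L-\frac{\nu}{2q^n}.
\]
Filter $V$ by the subspaces $V_\nu=V\cap u^\nu A[[u]]$. The inequality
shows that $V_\nu=0$ for $\nu>2q^nL$. It also shows that the coefficient
of $u^\nu$ embeds $V_\nu/V_{\nu+1}$ in the space of polynomials of
degree at most $L$. Therefore
\[
mD^2\le(2q^nL+1)(L+1).
\]
Dividing by $D^2$ and letting $D\to\infty$ gives $m\le2C_1^2n^2q^n$.

(b): The span in (a) is a domain of finite dimension over $K(j)$, so it
is a field $\mathcal K$. Each $\delta\in\Gamma$ defines a
$K(j)$-embedding $h\mapsto h\circ\delta$ of $\mathcal K$ into the field
of meromorphic functions on $\Omega$. The index in question is the
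number of embeddings that arise, and this is at most
$[\mathcal K:K(j)]$. \epf

\begin{rema}{\rm
Proposition \ref{bound} is a counterpart of the arithmetic holonomy
bound in Theorem 2.0.1 of \cite{CDT}. Such bounds descend from work of
Borel, P\'olya and Andr\'e, and counting sections along the filtration
by order of vanishing is in the spirit of \cite{BC}. Counting is
convenient here because $\Omega/A$ is not a punctured disc, so that
$u$-expansions generally have radius of convergence less than $1$. Only
leading coefficients are small, and the proof estimates no others.}
\end{rema}

\section{Independence of dilates, the proof of the main theorem and
some consequences}

In this section we prove that the noncongruence monodromy groups of the
dilates of a modular function are independent of one another. Theorem
\ref{main} then follows by comparison with Section 1. We use freely that
$\Gamma$ is generated by elementary matrices and maps onto every
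$\SL_2(A/N)$.

\begin{defi}{\rm
A homomorphism $\theta$ from $\Gamma(N)$ to a finite group $G$ is {\em
purely noncongruence} if $\theta(\Gamma(M))=G$ for every nonzero
multiple $M$ of $N$.}
\end{defi}

Let $P$ be a monic irreducible polynomial not dividing $N$, and write
$T=T_P$. Since
\[
T\mat abcd T^{-1}=\mat a{Pb}{c/P}d,
\]
conjugation by $T$ carries $\Gamma_0(P)$ into $\Gamma$, and it carries
$\Gamma(N)\cap\Gamma_0(P)$ into $\Gamma(N)$.

\begin{propo}\label{square}
Let $\theta:\Gamma(N)\to G$ be purely noncongruence, and assume that
$P\nmid N$ and $|P|>3$. Then the homomorphism
\[
\theta':\Gamma(NP)\to G\times G,\qquad
\gamma\mapsto(\theta(\gamma),\theta(T\gamma T^{-1})),
\]
is purely noncongruence.
\end{propo}

Again we begin with two lemmas. The first is an argument of Serre (see
\cite{T} and \cite{B}), and it depends on two of his theorems. Let $K_P$
be the completion of $K$ at $P$, with ring of integers $O_P$.
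\begin{description}
\item{(S1)} A dense subgroup of $\SL_2(K_P)$ is the free product of its
intersections with $\SL_2(O_P)$ and $T^{-1}\SL_2(O_P)T$, amalgamated
over their common part (\cite{S2}, Chapter II, Section 1.4).
\item{(S2)} Every subgroup of finite index in $\SL_2(A[1/P])$ contains
the kernel of reduction modulo a nonzero ideal (\cite{S1}, Th\'eor\`eme
2, for the set of places $\{P,\infty\}$).
\end{description}

\begin{lemma}\label{serre}
Let $P\nmid N$, and let $\alpha$ and $\beta$ be homomorphisms from
$\Gamma(N)$ to a finite group $S$. If
$\alpha(\gamma)=\beta(T\gamma T^{-1})$ for all
$\gamma\in\Gamma(N)\cap\Gamma_0(P)$, then $\ker\alpha$ is a congruence
subgroup.
\end{lemma}
\pf Let $\Sigma$ be the kernel of $\SL_2(A[1/P])\to\SL_2(A/N)$. It is
normalized by $T$. It is dense in $\SL_2(K_P)$, because it contains the
elementary matrices with entries in $NA[1/P]$. By (S1), $\Sigma$ is the
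free product of $\Gamma(N)$ and $T^{-1}\Gamma(N)T$ amalgamated over
$\Gamma(N)\cap\Gamma_0(P)$. So $\alpha$ and
$\gamma\mapsto\beta(T\gamma T^{-1})$ extend to a single homomorphism
$\Sigma\to S$. Apply (S2) to its kernel and intersect with $\Gamma(N)$.
\epf

\begin{lemma}\label{schur}
Let $\ell\ne p$ be a prime. A homomorphism
$\alpha:\Gamma(L)\to\Z/\ell\Z$ that is invariant under conjugation by
$\Gamma$ is zero.
\end{lemma}
\pf Otherwise $E=\Gamma/\ker\alpha$ is a central extension of
$\SL_2(A/L)$ by $\Z/\ell\Z$. Since $\Gamma$ is generated by elements of
order $p$, the abelianization of $E$ is a $p$-group, and so $\Z/\ell\Z$
lies in $[E,E]$. By Schur's theorem, $\ell$ then divides the order of
the Schur multiplier of $\SL_2(A/L)$.

We use two more standard facts (see \cite{Ka}, Chapter 2). The
multiplier of $G_1\times G_2$ is the product of the multipliers of $G_1$
and $G_2$ and of $G_1^{\rm ab}\otimes G_2^{\rm ab}$. The $\ell$-part of
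the multiplier of a finite group embeds in the multiplier of a Sylow
$\ell$-subgroup.

Now $\SL_2(A/L)$ is a product of groups $\SL_2(A/Q^m)$ with $Q$
irreducible, and their abelianizations are $p$-groups. A Sylow
$\ell$-subgroup of $\SL_2(A/Q^m)$ is isomorphic to one of $\SL_2(A/Q)$.
It is therefore cyclic or generalized quaternion, and its multiplier is
trivial. So $\ell$ does not divide the order of the multiplier of
$\SL_2(A/L)$, a contradiction. \epf

\noindent{\it Proof of Proposition \ref{square}}\hspace{2ex}
Suppose that $Y=\theta'(\Gamma(M))$ is a proper subgroup of $G\times G$
for some multiple $M$ of $NP$. Both projections of $Y$ are surjective,
since $\theta$ is purely noncongruence and
$T\Gamma(M)T^{-1}\supset\Gamma(MP)$. By Goursat's lemma there are a
finite simple group $S\ne1$ and surjections $\pi_1,\pi_2:G\to S$ such
that $\pi_1(y_1)=\pi_2(y_2)$ for all $(y_1,y_2)\in Y$.

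Write $M=N'P^m$ with $P\nmid N'$, so that $N\mid N'$. Let $\alpha$ and
$\beta$ be the restrictions of $\pi_1\theta$ and $\pi_2\theta$ to
$\Gamma(N')$. They are purely noncongruence. On the group
$I=\Gamma(N')\cap\Gamma_0(P)$ define $\psi$ by
\begin{equation}\label{psi}
\beta(T\gamma T^{-1})=\alpha(\gamma)\psi(\gamma).
\end{equation}
The homomorphisms $\alpha$ and $\gamma\mapsto\beta(T\gamma T^{-1})$
agree on the normal subgroup $\Gamma(M)$ of $I$, and they map it onto
$S$. Comparing their values at $\gamma x\gamma^{-1}$ for
$x\in\Gamma(M)$, we see that $\psi(\gamma)$ is central in $S$. Hence
$\psi$ is a homomorphism from $I/\Gamma(M)$ to the center of $S$.

We claim that $\psi(\gamma)$ depends only on the lower right entry of
$\gamma$ modulo $P$. The group $I/\Gamma(M)$ is the group $J$ of
matrices in $\SL_2(A/P^m)$ that are upper triangular modulo $P$. Since
$|P|>3$, there is a unit $x$ for which $x^2-1$ is also a unit.
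Conjugation by ${\rm diag}(x,x^{-1})$ then shows that every elementary
matrix in $J$ is a commutator. For $y$ divisible by $P$, put $v=1+y$.
The identity
\[
\mat1101\mat10y1=\mat10{y/v}1\mat v00{1/v}\mat1{1/v}01
\]
shows that ${\rm diag}(v,v^{-1})\in[J,J]$. Every element of $J$ is the
product of a lower elementary, a diagonal and an upper elementary matrix
in $J$, so the claim follows.

By Lemma \ref{serre}, $\psi$ is not trivial, for $\alpha$ maps every
congruence subgroup of $\Gamma(N')$ onto $S$. Thus $S$ has nontrivial
center, so $S=\Z/\ell\Z$ for a prime $\ell$. By the claim, $\ell$
divides $|P|-1$, and in particular $\ell\ne p$. From now on we write $S$
additively.

For $\delta\in\Gamma$ define a homomorphism on $\Gamma(N')$ by
\[
\alpha_\delta(\gamma)=\alpha(\delta\gamma\delta^{-1})-\alpha(\gamma),
\]
and define $\beta_\delta$ in the same way. If $\delta\in\Gamma_0(P)$,
then $\delta$ normalizes $I$, and
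$\psi(\delta\gamma\delta^{-1})=\psi(\gamma)$ by the claim. So
(\ref{psi}) gives
\[
\alpha_\delta(\gamma)=\beta_{T\delta T^{-1}}(T\gamma T^{-1})
\qquad(\gamma\in I).
\]
By Lemma \ref{serre}, $\alpha_\delta$ vanishes on a congruence subgroup.
Now $\alpha_\delta$ depends only on the class of $\delta$ in the finite
group $\Gamma/\Gamma(N')$, and $\Gamma_0(P)$ meets every class. Hence
there is a multiple $L$ of $N'$ such that $\alpha_\delta$ vanishes on
$\Gamma(L)$ for all $\delta\in\Gamma$. Lemma \ref{schur} shows that
$\alpha$ vanishes on $\Gamma(L)$. This is impossible, since $\alpha$ is
purely noncongruence. \epf

\begin{rema}{\rm
Proposition \ref{square} is a form of Ihara's lemma. Its ingredients
come from Section 4 of \cite{CDT}, where Serre's argument is combined
with a study of invariant characters. The conclusion drawn there is that
each new prime at least doubles a certain degree, and this has to be
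matched with an almost sharp upper bound. Here each new prime squares
the order of the monodromy group. We need this stronger growth because
of the factor $s+1$ in Proposition \ref{common}.}
\end{rema}

\noindent{\it Proof of Theorem \ref{main}}\hspace{2ex}
A subgroup of finite index in $\Gamma$ contains some $\mat10c1$ with
$c\ne0$, so (a) implies (b). Assume (b), with $f\ne0$. We may replace
$f$ by $xf_N=xf|_kT_N$. Indeed, $T_N^{-1}\gamma T_N$ is still not upper
triangular, and $T_N\Gamma(L)T_N^{-1}\supset\Gamma(LN)$ for every $L$.
So we may assume that $f\in\cR$.

For every $b\in A$, the matrix $\gamma\mat1b01\gamma^{-1}$ fixes $f$ in
weight $k$. If $b\ne0$ is sufficiently divisible, this matrix lies in
$\Gamma(t)$. Its lower left entry is nonzero because $\gamma$ is not
upper triangular. It therefore fixes the function
\[
h=f\varepsilon^{-k}\in\cR
\]
in weight $0$ (recall (\ref{eps})). By Proposition \ref{bound}(b), $h$
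is fixed by a normal subgroup $H$ of finite index in $\Gamma$. It is
enough to show that $h$ is fixed by a congruence subgroup.

Suppose that it is not. Choose a new $N$ for which the image $G$ of
$\Gamma(N)$ in $\Gamma/H$ is as small as possible. Then the projection
$\theta:\Gamma(N)\to G$ is purely noncongruence. For
$\delta\in\Gamma(N)$, the function $h\circ\delta$ depends only on
$\theta(\delta)$, and at least two different functions arise.

Let $r\ge1$. For $1\le i\le r$ choose a monic irreducible polynomial
$P_i$ of degree $\deg N+1+i$, and put $M=P_1\cdots P_r$. The $P_i$ are
distinct and prime to $N$, and $|P_i|>3$. Also $\deg M=O(r^2)$. Let $a$
run through the $2^r$ monic divisors of $M$. Applying Proposition
\ref{square} $r$ times, we find that
\[
\Gamma(NM)\to G^{2^r},\qquad
\delta\mapsto\big(\theta(T_a\delta T_a^{-1})\big)_{a\mid M},
\]
is surjective. Since
$h_a\circ\delta=(h\circ T_a\delta T_a^{-1})_a$, the $\Gamma$-orbit of
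the tuple $(h_a)_{a\mid M}$ has at least $2^{2^r}$ elements.

On the other hand, all the $h_a$ lie in $\cR$. By Proposition
\ref{common}, they are fixed by one matrix $\mat10c1$ with $c\ne0$ and
$\deg c\le(s+1)(\deg M+1)$, where $s$ does not depend on $r$.
Proposition \ref{bound}(b) now gives
\[
2^{2^r}\le Cn^2q^n,\qquad n=2\deg c+1=O(r^2).
\]
This is false for large $r$. \epf

\begin{rema}{\rm
The count of logarithms is what makes the last inequality fail. If the
$s$ logarithms of each of the $2^r$ dilates were treated as unrelated,
we would get only $n=O(2^r)$, and there would be no contradiction.}
\end{rema}

We finish with two consequences. A {\em weakly holomorphic modular form}
of weight $k$ on a subgroup of finite index in $\Gamma$ is a holomorphic
function $f$, invariant in weight $k$ under that subgroup, such that for
each $\gamma\in\GL_2(A)$ some $u^m\,(f|_k\gamma)$ is bounded for large
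$\im z$. For such forms the denominators are either bounded or
exponentially large at a single prime.

\begin{corol}
Let $f$ be a weakly holomorphic modular form on a subgroup of finite
index in $\Gamma$, with an expansion $\sum x_\nu v^\nu\in K((v))$, where
$v=u(z/N)$. If $f$ is not modular on a congruence subgroup, then there
are an irreducible $P\in A$ and a number $\eta>0$ such that
${\rm ord}_P(x_\nu)\le-\eta\nu$ for infinitely many $\nu$.
\end{corol}
\pf Let $k$ be the weight, and put $y=f^\kappa\Delta^{-k}$. The
elementary symmetric functions of the finitely many
$\GL_2(A)$-translates of $y$ are invariant, holomorphic on $\Omega$ and
meromorphic at $\infty$. So they are polynomials in $j$, and $y$
satisfies a monic equation over $\Ci[j]$. Both $y$ and $j$ lie in
$K((v))$. Applying a $K$-linear projection $\Ci\to K$ to the
coefficients, we get a monic equation over $K[j]$. Now $j$ and
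$\Delta^{\pm1}$ lie in $A((v))$ by (\ref{carlitz}). It follows that
$F=xv^mf$ is integral over $A[[v]]$ for some nonzero $x\in A$ and some
$m\ge0$.

Suppose that no $P$ and $\eta$ exist. Then for every $P$, the series
$F=\sum b_\nu v^\nu$ converges $P$-adically for $0<|v|_P<1$. For
$0<\sigma<1$, the Gauss norm $\max_\nu|b_\nu|_P\,\sigma^\nu$ is a
multiplicative ultrametric norm on the ring of such series. It is at
most $1$ on $A[[v]]$, and hence on the integral element $F$. Letting
$\sigma\to1$ gives $|b_\nu|_P\le1$ for all $\nu$ and $P$. So $f$ has
bounded denominators, contrary to Theorem \ref{main}. \epf

The second consequence is the analogue of Mason's conjecture on
vector-valued modular forms, whose classical case is also proved in
\cite{CDT}. The representation is not assumed to have finite image.

\begin{corol}\label{vv}
Let $\rho:\Gamma\to\GL_m(\Ci)$ be a representation under which the group
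of matrices $\mat1b01$ has finite image. Let ${\bf f}$ be a column
vector of holomorphic functions on $\Omega$ with
${\bf f}|_k\gamma=\rho(\gamma){\bf f}$ for all $\gamma\in\Gamma$. Then
every component of ${\bf f}$ with bounded denominators is invariant in
weight $k$ under a congruence subgroup. If there is a nonzero such
component and $\rho$ is irreducible, then $\ker\rho$ is a congruence
subgroup.
\end{corol}
\pf The normal subgroup $\ker\rho$ contains some $\mat1b01$ with
$b\ne0$, and hence also its conjugate $\mat10{-b}1$. So Theorem
\ref{main}(b) gives the first assertion.

For the second, let $\Gamma(N)$ fix a nonzero component. The linear
forms $\xi$ on $\Ci^m$ for which $\Gamma(N)$ fixes $\xi\circ{\bf f}$
form a nonzero $\Gamma$-stable subspace of the dual space. By
irreducibility, $\Gamma(N)$ fixes ${\bf f}$. The values of ${\bf f}$
span a nonzero $\Gamma$-stable subspace of $\Ci^m$, which must be all of
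$\Ci^m$. Therefore $\rho$ is trivial on $\Gamma(N)$. \epf

\begin{rema}{\rm
Some hypothesis on $\rho$ is needed in Corollary \ref{vv}. The functions
$z^i\Delta(z)$, $0\le i\le\kappa$, form a vector-valued form of weight
$0$, and its component $\Delta\in\cR$ is not invariant in weight $0$
under any congruence subgroup. Note also that our results concern
coefficients in $K$, as does the question in \cite{CDT}. We make no
claim about coefficients in a proper extension of $K$.}
\end{rema}

\begin{thebibliography}{CDT}

\bibitem[B]{B} G. Berger, Hecke operators on noncongruence subgroups,
{\em C. R. Acad. Sci. Paris S\'er. I Math.} {\bf 319} (1994), 915--919.

\bibitem[BC]{BC} J.-B. Bost and F. Charles, Quasi-projective and
formal-analytic arithmetic surfaces, arXiv:2206.14242.

\bibitem[CDT]{CDT} F. Calegari, V. Dimitrov and Y. Tang, The unbounded
denominators conjecture, {\em J. Amer. Math. Soc.} {\bf 38} (2025),
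627--702; arXiv:2109.09040.

\bibitem[Ge]{Ge} E.-U. Gekeler, On the coefficients of Drinfeld modular
forms, {\em Invent. Math.} {\bf 93} (1988), 667--700.

\bibitem[Go]{Go} D. Goss, $\pi$-adic Eisenstein series for function
fields, {\em Compositio Math.} {\bf 41} (1980), 3--38.

\bibitem[Gu]{Gu} E. Guo, Quantitativity in the unbounded denominators
conjecture, arXiv:2612.00929.

\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic
tensor category theory, II: Logarithmic formal calculus and properties
of logarithmic intertwining operators, arXiv:1012.4196.

\bibitem[Ka]{Ka} G. Karpilovsky, {\em The Schur Multiplier}, Clarendon
Press, Oxford, 1987.

\bibitem[KM]{KM} M. Knopp and G. Mason, Logarithmic vector-valued
modular forms, {\em Acta Arith.} {\bf 147} (2011), 261--282.

\bibitem[S1]{S1} J.-P. Serre, Le probl\`eme des groupes de congruence
pour $\SL_2$, {\em Ann. of Math.} {\bf 92} (1970), 489--527.

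\bibitem[S2]{S2} J.-P. Serre, {\em Trees}, Springer, Berlin, 1980.

\bibitem[T]{T} J. G. Thompson, Hecke operators and noncongruence
subgroups (with a letter from J.-P. Serre), in: {\em Group Theory
(Singapore, 1987)}, de Gruyter, Berlin, 1989, 215--224.

\end{thebibliography}

\end{document}
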